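\documentclass[reqno,10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Metastability and mixing time of Glauber--Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

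\begin{abstract}
We prove that the superposition of rapid stirring and spin flips on the discrete
torus is metastable whenever its hydrodynamic equation has several wells, in
\emph{every} dimension and for \emph{all} strictly positive local flip rates.
Tunnelling times are asymptotically exponential and the motion among the wells
is asymptotically Markovian. We identify the exponential growth rates of the
tunnelling times and of the mixing time, which answers a question of Tsunoda.
Neither reversibility, attractiveness nor concavity is assumed. The main step
shows that two macroscopically close configurations can be made to coalesce at
an arbitrarily small large-deviation cost.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Metastability of reaction--diffusion lattice gases}

We consider the Markov chain $(\eta_t)$ on $\Omega_N=\{0,1\}^{\TT_N^d}$, where
$\TT_N^d$ is the discrete torus with $n:=N^d$ sites, with generator
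\begin{equation}\label{e:gen}
 L_Nf(\eta)=N^2\sum_{\{x,y\}:\,x\sim y}\big[f(\eta^{xy})-f(\eta)\big]
 +\sum_x c_x(\eta)\big[f(\eta^x)-f(\eta)\big].
\end{equation}
Here $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged, $\eta^x$ is
$\eta$ with the value at $x$ flipped, and $c_x(\eta)=c(\eta(x+\cdot))$ for a
fixed function $c$. The first sum is the stirring (Kawasaki) part and the second
is the Glauber part. De Masi, Ferrari and Lebowitz \cite{DFL} showed that the
particle density converges as $N\to\infty$ to the solution of
\begin{equation}\label{e:pde}
 \partial_t\rho=\Delta\rho+F(\rho),\qquad F=B-D,
\end{equation}
where $B(r)$ and $D(r)$ are the means of $(1-\eta(0))c(\eta)$ and
$\eta(0)c(\eta)$ under the Bernoulli measure of density $r$.

We call \emph{wells} the zeros of $F$ at which it changes sign from positive to
negative. If there are several, the chain is expected to spend exponentially long
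periods near one well and then to jump to another one at an unpredictable time.
Proving this is listed as an open problem in \cite{FLT}. Tsunoda
\cite[Remark 2.3]{Ts} traces the problem back to \cite[Chapter 10]{KL}, and asks
in particular whether the mixing time has an exponential growth rate.

\begin{example}\label{ex:dfl}
The original model of \cite{DFL} has, in the spin variables $\sigma=2\eta-1$,
\[
 c=\big(1-\vartheta\sigma(0)\sigma(e_1)\big)\big(1-\vartheta\sigma(0)\sigma(-e_1)\big),
 \qquad 0\le\vartheta<1 .
\]
With $s=2r-1$ one finds $B=(1-r)(1+\vartheta s)^2$ and
$F=s(2\vartheta-1-\vartheta^2s^2)$. For $\vartheta>1/2$ there are two wells,
$s=\pm\sqrt{2\vartheta-1}/\vartheta$. In this regime the invariant measure is not
known explicitly, and $B$ is not concave.
\end{example}

In this paper we establish the expected picture for all strictly positive local
rates and all $d\ge1$.

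\subsection{Literature and approach}

Dynamical large deviations for \eqref{e:gen} were first studied in \cite{JLV},
following \cite{KOV}. The lower bound for general paths was obtained in $d=1$ in
\cite{BL,LT} for concave $B$ and $D$, and \cite{FLT} derived from it the large
deviations of the invariant measure. The results closest to ours are those of
Tsunoda \cite{Ts}, also in $d=1$. He proves that the mixing time is at least
$e^{h_0N}$, for some $h_0>0$, if there are several wells. For a single well he
proves an exponential law for the hitting times of rare events, using the rapid
mixing established in \cite{TT} for attractive rates. Exponential laws for
certain exit times were obtained earlier by Hinojosa \cite{Hi}.

Large deviations describe only the density, which is not a Markov process. An
exponential law, or an upper bound on the mixing time, requires in addition that
the \emph{configuration} forgets its initial value before it leaves a well
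\cite{CGOV,MOS}. With no explicit invariant measure and no monotonicity, this is
the main difficulty.

We resolve it with an idea of Agazzi, Andreis, Patterson and Renger \cite{AAPR}.
They move a jump process away from a set where its rates vanish by prescribing
which jumps occur, but not when. The number of jumps is estimated by a Poisson
probability, and their types by a product of rates whose logarithm is a Riemann
sum for a convergent integral. We use this estimate in the opposite direction,
and for a \emph{pair} of configurations. The degenerate set is the diagonal: the
rate at which a flip removes a discrepancy vanishes linearly with the number of
discrepancies. A coupling of the stirring first leaves only $\theta n$
discrepancies, with $\theta$ small. We then prescribe the flips that remove all
of them, at a cost that vanishes with $\theta$. This gives a Doeblin bound with
constant $e^{-\eps n}$ for every $\eps>0$, which suffices because leaving a well
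takes a time $e^{\kappa n}$ with $\kappa>0$ fixed.

The remaining arguments follow Freidlin and Wentzell \cite{FW}. The
large-deviation bounds that they require are an auxiliary tool here. We include
their proof, along the lines of \cite{JLV,BL,LT}, because the versions cited
above do not cover our setting.

\subsection{Outline}
Section~\ref{s:res} fixes the notation and states Theorems~\ref{t:meta}
and~\ref{t:mix}. The coalescence estimate is proved in Section~\ref{s:coal}.
Section~\ref{s:ld} contains the large-deviation bounds and Section~\ref{s:V} the
properties of the quasi-potential. These are combined in Section~\ref{s:proofs}.
Section~\ref{s:opt} shows that the range of thresholds in Theorem~\ref{t:mix}
cannot be enlarged, and Section~\ref{s:sym} lists the symbols.

\section{Notation and results}\label{s:res}

Let $\M$ be the set of measurable functions $\TT^d\to[0,1]$ on the unit torus,
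with the norm $\|\cdot\|_{-2}$ of $H^{-2}(\TT^d)$. This norm metrizes weak
convergence on $\M$, and $\M$ is compact. The \emph{mass} of $u\in\M$ is
$\int u$. We identify $\eta\in\Omega_N$ with the step function
$z\mapsto\eta(\lfloor Nz\rfloor)$, and write $X_t$ for $\eta_t$ seen as an element
of $\M$. Paths in $\M$ are compared in the uniform distance.

We write $\PP_\eta$ for the law of the chain, $p_t(\eta,\cdot)$ for its
transition kernel, and $p_t^0(\eta,\cdot)$ for the kernel of the stirring part
alone. The heat semigroup on $\TT^d$ is $S_t$. Unless stated otherwise, limits and
$o(1)$ refer to $N\to\infty$.

\subsection{Assumptions}
The following is in force throughout, and nothing else is assumed.

\begin{assumption}[Flip rates]\label{a:c}
The function $c$ depends on finitely many coordinates, and
$0<c_-\le c\le c_+<\infty$.
\end{assumption}

The chain is then irreducible, with invariant measure $\mu_N$. Moreover
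$B(r)=(1-r)\tilde B(r)$ and $D(r)=r\tilde D(r)$, with polynomials
$\tilde B,\tilde D$ that map $[0,1]$ to $[c_-,c_+]$. Hence $F(0)>0>F(1)$, and there
are finitely many wells $r_1<\dots<r_m$, with $m\ge1$. We regard them as constant
profiles and set
\[
 U_i^\delta:=\{u\in\M:\|u-r_i\|_{-2}<\delta\},\qquad
 U^\delta:=\bigcup_{i\le m}U_i^\delta .
\]

\subsection{The quasi-potential}
Let $\rho\in C([0,T];\M)$. Integrable functions $j,k^+,k^-$ on $[0,T]\times\TT^d$,
with $j$ vector valued and $k^\pm\ge0$, are \emph{fluxes} for $\rho$ if, weakly,
\begin{equation}\label{e:ce}
 \partial_t\rho=\Delta\rho-\nabla\cdot j+k^+-k^- .
\end{equation}
With $\chi(r)=r(1-r)$ and $\Hc(k|b)=k\log(k/b)-k+b$, put
\begin{equation}\label{e:I}
 \A(\rho,j,k^\pm):=\int_0^T\!\!\int_{\TT^d}\frac{|j|^2}{4\chi(\rho)}
 +\Hc\big(k^+|B(\rho)\big)+\Hc\big(k^-|D(\rho)\big),\qquad
 I_T(\rho):=\inf_{\text{fluxes}}\A(\rho,j,k^\pm).
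\end{equation}
We set $I_T=\infty$ on discontinuous paths. The action is additive under
concatenation, so the quasi-potential
\[
 V(u,w):=\inf\{I_T(\rho):T>0,\ \rho_0=u,\ \rho_T=w\}
\]
satisfies the triangle inequality. Write $V_{ij}=V(r_i,r_j)$. Let $W_k$ be the
least value of $\sum_{(i\to j)\in g}V_{ij}$ over the spanning forests $g$ on
$\{1,\dots,m\}$ with $k$ roots and arcs directed towards the roots. Define
\begin{equation}\label{e:Gamma}
 H_i:=\min_{j\ne i}V_{ij},\qquad \Gamma:=W_1-W_2,
\end{equation}
with $\Gamma:=0$ if $m=1$.

\subsection{Main results}
Let $\delta_0$ be the radius given by Lemma~\ref{l:stable} and fix
$\delta\in(0,\delta_0]$. Let $\tau_i$ be the hitting time of
$\bigcup_{j\ne i}U_j^\delta$ and $J_i$ the index of the set that is hit. Let $Y_t$
be the index of the last of the sets $U_1^\delta,\dots,U_m^\delta$ visited up to
time $t$.

\begin{thm}\label{t:meta}
Let $m\ge2$. There are numbers $\beta_N(i)>0$ and probability vectors
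$\pi_N(i,\cdot)$ such that the following holds for every $i$.
\begin{enumerate}[a)]
\item Uniformly in $\eta\in U_i^\delta$, $t\ge0$ and $j\ne i$,
\[
 \PP_\eta\big(\tau_i>t\beta_N(i),\ J_i=j\big)-\pi_N(i,j)\,e^{-t}\to0,\qquad
 \EE_\eta[\tau_i]/\beta_N(i)\to1 .
\]
\item $N^{-d}\log\beta_N(i)\to H_i\in(0,\infty)$.
\item Put $\beta_N=\min_l\beta_N(l)$ and
$q_N(l,j)=\pi_N(l,j)\beta_N/\beta_N(l)\in[0,1]$, and start the chain in
$U_i^\delta$. Along every subsequence on which $q_N\to q$, the process
$(Y_{t\beta_N})_{t\ge0}$ converges in law, in the Skorohod topology, to the Markov
chain with rates $q$ started at $i$. For each $t>0$, the probability that
$X_{t\beta_N}\in U^\delta_{Y_{t\beta_N}}$ tends to $1$.
\end{enumerate}
\end{thm}

The second result concerns
$\tmix(\alpha):=\inf\{t:\max_\eta\|p_t(\eta,\cdot)-\mu_N\|_{\TV}\le\alpha\}$.

\begin{thm}\label{t:mix}
For every $m\ge1$ and $\alpha\in(0,1/2)$,
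\[
 \lim_{N\to\infty}N^{-d}\log\tmix(\alpha)=\Gamma .
\]
In particular, the mixing time is exponentially large if and only if there are at
least two wells.
\end{thm}

\begin{remark}
For two wells $\Gamma=\min(V_{12},V_{21})$. If $V_{12}<V_{21}$, then
$q_N(1,2)\to1$ and $q_N(2,1)\to0$. If $c(1-\eta)=c(\eta)$, as in
Example~\ref{ex:dfl}, then $\beta_N(1)/\beta_N(2)\to1$ by symmetry and part a), so
the limit is the two-state chain with unit rates. In both cases no subsequence is
needed. We do not determine the subexponential factor in $\beta_N(i)$. For this
reason we do not claim that $q_N$ converges when barriers coincide by accident.
\end{remark}

\section{Proof of the coalescence estimate}\label{s:coal}

This section is devoted to the following Doeblin bound.

\begin{proposition}\label{p:coal}
For every $\eps>0$ there are $h,\delta>0$ such that, for all large $N$ and all
$\eta,\xi\in\Omega_N$ with $\|\eta-\xi\|_{-2}\le\delta$,
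\[
 \|p_{2h}(\eta,\cdot)-p_{2h}(\xi,\cdot)\|_{\TV}\le1-e^{-\eps n}.
\]
\end{proposition}

Such configurations may differ at every site. In Section~\ref{s:coupling} we
reduce the number of discrepancies by stirring alone. In Section~\ref{s:jump} we
remove the remaining ones by flips.

\subsection{Construction of the coupling}\label{s:coupling}
We need the superexponential estimate of \cite{KOV} for a finite alphabet
$\mathsf A$ (compare \cite{CRW}). Let $(\zeta_t)$ be a Markov chain on
$\mathsf A^{\TT_N^d}$ with generator $N^2L^0+L'$, where $L^0$ exchanges the letters
across each bond at rate one. Assume that, in $\ell^2$ of the counting measure,
\begin{equation}\label{e:pert}
 \la\psi,L'\psi\ra\le C_0n\|\psi\|^2
\end{equation}
with $C_0$ independent of $N$. This holds if $L'$ is a sum of $O(n)$ terms
$g(\zeta)[f(\sigma\zeta)-f(\zeta)]$ with $\sigma$ a bijection and $|g|$ uniformly
bounded. In particular it holds for \eqref{e:gen}. For a local function $\phi$,
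write $\phi_x$ for its translate and $\Phi(u)$ for its mean under the product
measure with marginal $u$. Let $u^a_t(x)$ be the empirical distribution of the
letters of $\zeta_t$ in the cube of radius $aN$ around $x$.

\begin{lemma}\label{l:repl}
For every continuous $G$ and all $T,\eps>0$,
\[
 \lim_{a\to0}\limsup_{N\to\infty}\frac1n\log\max_\zeta\PP_\zeta\Big(\Big|\int_0^T
 \frac1n\sum_xG(t,x/N)\big[\phi_x(\zeta_t)-\Phi(u^a_t(x))\big]dt\Big|>\eps\Big)
 =-\infty .
\]
\end{lemma}

The proof is given at the end of the section. Write $Z(\eta,\xi)$ for the number
of sites at which $\eta$ and $\xi$ differ.

\begin{lemma}\label{l:few}
For all $h,\theta>0$ there is $\delta>0$ with the following property. If $N$ is
large and $\|\eta-\xi\|_{-2}\le\delta$, then $p_h^0(\eta,\cdot)$ and
$p_h^0(\xi,\cdot)$ have a coupling under which $Z\le\theta n$ with probability at
least $1/2$.
\end{lemma}

\begin{proof}
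By compactness of $\M$ it suffices to treat sequences $\eta^N,\xi^N$ that converge
to the same profile, possibly along a subsequence. Fix $\lambda>0$ and let
$N^2\ge\lambda$. Give a site the sign $+$ if $(\eta(x),\xi(x))=(1,0)$ and the sign
$-$ if $(\eta(x),\xi(x))=(0,1)$. Call a bond \emph{opposed} if its ends carry
opposite signs.

Across a bond that is not opposed, exchange both configurations simultaneously at
rate $N^2$. Across an opposed bond, exchange both at rate $N^2-\lambda$, only
$\eta$ at rate $\lambda$, and only $\xi$ at rate $\lambda$. Each marginal is a
stirring process. The pair is a chain with alphabet $\{0,1\}^2$ that satisfies
\eqref{e:pert}.

A single exchange across an opposed bond removes two discrepancies, and no move
creates any. So $Z_t$ is nonincreasing and has drift $-4\lambda O_t$, where $O_t$
is the number of opposed bonds. Since $Z_0\le n$, we get
$\EE\int_0^hO_t\,dt\le n/(4\lambda)$. Let $u^\pm_t(x)$ be the densities of the two
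signs in the cube of radius $aN$ around $x$. Lemma~\ref{l:repl} gives
\[
 \lim_{a\to0}\limsup_{N\to\infty}\ \EE\int_0^h\frac1n\sum_xu_t^+(x)u_t^-(x)\,dt
 \le\frac1{8d\lambda}.
\]
The difference $u^+_t-u^-_t$ is a block average of $\eta_t-\xi_t$. For fixed $a$
it tends to zero in probability, because both stirring processes converge to the
same solution of the heat equation \cite[Chapter 4]{KL}. We may therefore replace
$u^+u^-$ by $(u^++u^-)^2/4$. By Jensen's inequality the spatial mean of the latter
is at least $(Z_t/2n)^2\ge(Z_h/2n)^2$. Hence
$\limsup_N\EE(Z_h/n)^2\le(2d\lambda h)^{-1}$. Choose $\lambda$ so that this is less
than $\theta^2/2$ and apply Markov's inequality.
\end{proof}

\subsection{Jump bounds}\label{s:jump}
The next estimate is the analogue of the escape estimate of \cite{AAPR}.

\begin{lemma}\label{l:jump}
For all $\eta,\xi\in\Omega_N$ and $h>0$, with $Z=Z(\eta,\xi)$,
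\[
 p_h(\eta,\cdot)\ge(c_-h)^Ze^{-c_+nh}\,p_h^0(\xi,\cdot).
\]
\end{lemma}

\begin{proof}
Construct $\eta_t$ from the exchange clocks and an independent Poisson clock of
rate $c_+n$. At each ring of the latter, pick a uniform site $x$ and a uniform
number in $[0,1]$, and flip $x$ if the number is at most $c_x/c_+$. Let $\xi_t$ be
obtained from $\xi$ by the same exchanges and no flips. Exchanges preserve
$Z(\eta_t,\xi_t)$, and a flip at a discrepancy lowers it by one.

Condition on the exchanges. We require that the clock rings exactly $Z$ times in
$[0,h]$, and that each ring picks a current discrepancy and a number at most
$c_-/c_+$. The conditional probability of this event is
\begin{equation}\label{e:counttype}
 \underbrace{e^{-c_+nh}\frac{(c_+nh)^Z}{Z!}}_{\text{number of jumps}}\ \times\
 \underbrace{\prod_{k=1}^Z\frac{c_-k}{c_+n}}_{\text{types of jumps}}
 =(c_-h)^Ze^{-c_+nh}.
\end{equation}
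On this event $\eta_h=\xi_h$, and $\xi_h$ has law $p_h^0(\xi,\cdot)$.
\end{proof}

For $Z\sim\theta n$, the logarithm of the product in \eqref{e:counttype}, divided
by $n$, is a Riemann sum for $\int_0^\theta\log(c_-s/c_+)\,ds$. The integrability of
this logarithm is what makes the diagonal accessible at small cost.

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{p:coal}]
Choose $h<1/c_-$ with $2c_+h<\eps/3$. Then choose $\theta$ with
$\theta\log(1/(c_-h))<\eps/3$, and take $\delta$ and the coupling $(\eta',\xi')$
from Lemma~\ref{l:few}. Apply Lemma~\ref{l:jump} with $Z=0$ on $[0,h]$. On
$[h,2h]$ apply it to the pairs $(\eta',\xi')$ and $(\xi',\xi')$. It follows that
both $p_{2h}(\eta,\cdot)$ and $p_{2h}(\xi,\cdot)$ dominate the measure
\[
 e^{-2c_+nh}(c_-h)^{\theta n}\,
 \EE\big[\mathbf 1\{Z(\eta',\xi')\le\theta n\}\,p_h^0(\xi',\cdot)\big].
\]
Its mass is at least $\frac12e^{-2\eps n/3}$.
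\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:repl}]
By linearity take $\phi=\prod_{i\le k}\mathbf 1\{\zeta(y_i)=\mathsf a_i\}$ with
distinct $y_i$. Then $\Phi(u^a(x))$ is the average of
$\prod_i\mathbf 1\{\zeta(x+z_i)=\mathsf a_i\}$ over $z_1,\dots,z_k$ in the cube of
radius $aN$. Up to an error $o(1)$ we may take the $z_i$ distinct from each other
and from the $y_i$. The product then equals $\phi_x\circ\sigma$, where $\sigma$
transposes $x+y_i$ and $x+z_i$ for each $i$. For $\|\psi\|=1$,
\[
 |\la(\phi_x-\phi_x\circ\sigma)\psi,\psi\ra|\le2\|\psi\circ\sigma-\psi\|.
\]
The map $\sigma$ is a product of $O(aN)$ exchanges across bonds. With
$\mathcal D(\psi)=\la\psi,-L^0\psi\ra$, the Cauchy--Schwarz inequality gives
$\sum_x\|\psi\circ\sigma-\psi\|^2\le C(aN)^2\mathcal D(\psi)$. So
$R_t:=\sum_xG(t,x/N)[\phi_x-\Phi(u^a(x))]$ satisfies
$|\la R_t\psi,\psi\ra|\le CaN\sqrt{n\mathcal D(\psi)}+o(n)$. The Feynman--Kac
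formula and \eqref{e:pert} yield, for $\lambda>0$,
\begin{align*}
 \EE_\zeta\,e^{\pm\lambda\int_0^TR_t(\zeta_t)dt}
 &\le|\mathsf A|^{n/2}\exp\int_0^T\sup_{\|\psi\|=1}
 \big\{\pm\lambda\la R_t\psi,\psi\ra-N^2\mathcal D(\psi)+C_0n\big\}dt\\
 &\le\exp\big\{C(1+\lambda^2a^2)n+o(n)\big\}.
\end{align*}
Apply Chebyshev's inequality, then let $a\to0$ and $\lambda\to\infty$.
\end{proof}

\section{Large-deviation bounds}\label{s:ld}

\begin{proposition}\label{p:ld}
Fix $T>0$.
\begin{enumerate}[a)]
\item For every closed set $\mathcal C$ of c\`adl\`ag paths,
$\limsup_Nn^{-1}\log\max_\eta\PP_\eta(X\in\mathcal C)\le-\inf_{\mathcal C}I_T$.
\item Let $I_T(\rho)<\infty$ and let $\rho_0$ have mass in $(0,1)$. For all
$\eps,s>0$ there is $\delta>0$ such that, for large $N$ and
$\|\eta-\rho_0\|_{-2}\le\delta$,
\[
 \PP_\eta\Big(\sup_{t\le T}\|X_t-\rho_t\|_{-2}<s\Big)\ge e^{-n(I_T(\rho)+\eps)}.
\]
\end{enumerate}
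\end{proposition}

\subsection{The rate functional}
For smooth $G$ on $[0,T]\times\TT^d$, let
\begin{align*}
 \ell_\rho(G)&=\la\rho_T,G_T\ra-\la\rho_0,G_0\ra
 -\int_0^T\la\rho_t,\partial_tG+\Delta G\ra\,dt,\\
 \Psi_\rho(f,g_+,g_-)&=\iint\chi(\rho)|f|^2+B(\rho)(e^{g_+}-1)+D(\rho)(e^{g_-}-1),
\end{align*}
and $\mathcal J_G(\rho)=\ell_\rho(G)-\Psi_\rho(\nabla G,G,-G)$.

\begin{lemma}\label{l:I}
For continuous $\rho$ we have $I_T(\rho)=\sup_G\mathcal J_G(\rho)$, and the infimum
in \eqref{e:I} is attained when it is finite. The sublevel sets of $I_T$ are
compact, and a convergent sequence in such a set converges in
$L^2([0,T]\times\TT^d)$. The zeros of $I_T$ are the solutions of \eqref{e:pde}.
\end{lemma}

\begin{proof}
Young's inequality gives $\mathcal J_G\le\A$ for all fluxes. Conversely, let
$K=\sup_G\mathcal J_G(\rho)<\infty$. By the Hahn--Banach theorem,
$(\nabla G,G,-G)\mapsto\ell_\rho(G)$ extends to a linear functional on
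$C([0,T]\times\TT^d;\mathbb R^{d+2})$ that is dominated by the convex function
$K+\Psi_\rho$. It is bounded on the unit ball, so it is given by measures
$(j,k^+,k^-)$, which satisfy \eqref{e:ce}. The Legendre transform of $\Psi_\rho$ at
these measures is at most $K$. By the variational formulas for the $L^2$ norm and
the entropy, they are therefore fluxes with $\A\le K$. The last assertion of the
lemma follows.

On a sublevel set, $j$ is bounded in $L^2$ and $k^\pm$ is uniformly integrable. By
\eqref{e:ce} the paths are equicontinuous. Applying $S_s$ to \eqref{e:ce}, testing
with $S_s\rho$ and letting $s\to0$ gives
$\iint|\nabla\rho|^2\le1+\|j\|_2^2+2\|k^+\|_1$. By interpolation between $H^1$ and
$H^{-2}$, convergent sequences converge in $L^2$. Each $\mathcal J_G$ is continuous
along them, so sublevel sets are closed, and hence compact.
\end{proof}

In particular, by Proposition~\ref{p:ld}a), \emph{a closed set that contains no
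solution of \eqref{e:pde} has exponentially small probability, uniformly in the
initial configuration.} Also, solutions of \eqref{e:pde} depend continuously on
their initial value in $\M$, since they are unique and form a compact set.

\subsection{Upper bound}

\begin{proof}[Proof of Proposition~\ref{p:ld}a)]
For $f_t=n\la X,G_t\ra$, consider the mean-one martingale
\[
 M_t=\exp\Big\{f_t(\eta_t)-f_0(\eta_0)
 -\int_0^te^{-f}(\partial_s+L_N)e^f(\eta_s)\,ds\Big\}.
\]
By Taylor expansion, $n^{-1}e^{-f}(\partial_t+L_N)e^f$ equals, up to $o(1)$,
\[
 \la X,\partial_tG+\Delta G\ra+\frac1n\sum_x\Big[\frac12\sum_{q\le d}(\partial_qG)^2
 \big(\eta(x)-\eta(x+e_q)\big)^2+c_x\big(e^{(1-2\eta(x))G}-1\big)\Big].
\]
Let $\rho$ be continuous. On a small ball around $\rho$, the block averages of $X$
at scale $a$ are uniformly close to those of $\rho$. The latter converge to $\rho$
in $L^1$ as $a\to0$. Given $\eps$, choose first $a$ and then the radius of the
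ball. By Lemma~\ref{l:repl}, $M_T\ge e^{n(\mathcal J_G(\rho)-\eps)}$ on the ball,
outside an event of probability $e^{-n/\eps}$. The ball therefore has probability
at most $e^{-n(\mathcal J_G(\rho)-\eps)}+e^{-n/\eps}$, uniformly in $\eta$.

Next use $M$ with $\lambda G$ in place of $G$, where $G$ does not depend on time.
Doob's inequality gives
\[
 \PP_\eta\Big(\sup_{t\le h}\la X_{s+t}-X_s,G\ra>\eps\Big)
 \le e^{-n(\lambda\eps-hC(\lambda,G))}.
\]
Since $\M$ is compact, the Arzel\`a--Ascoli argument \cite[Chapter 10]{KL} provides
for each $K$ a compact set of continuous paths such that $X$ lies outside any given
neighbourhood of it with probability at most $e^{-Kn}$, for large $N$. Cover this
set by finitely many balls, each of which either misses $\mathcal C$ or is centred
in $\mathcal C$ and chosen as above. Lemma~\ref{l:I} concludes the proof.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Proposition~\ref{p:ld}b)]
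Let $u=\rho_0$ and let $j,k^\pm$ be optimal fluxes. We first regularize the path
without moving its initial point. Let $\varphi$ be a smooth probability density
supported in $(b,2b)$, with $b$ small, and put
$(\mathsf Mf)_t=\int_0^t\varphi(s)S_sf_{t-s}\,ds$. Define
\[
 \rho^b_t=(1-b)(\mathsf M\rho)_t+\Big[b+(1-b)\int_t^\infty\varphi\Big]S_tu,\qquad
 (j^b,k^{\pm,b})=(1-b)\,\mathsf M(j,k^\pm).
\]
This is an average of the heat flow from $u$ and of the paths that follow the heat
flow up to time $s$ and $S_s\rho_{t-s}$ afterwards. So \eqref{e:ce} holds. The new
fluxes are smooth and vanish for $t\le b$. For $t\ge b$ the path $\rho^b$ is smooth
and bounded away from $0$ and $1$, because $S_tu$ is. As $b\to0$, we have
$\rho^b\to\rho$ uniformly in $\M$, and $(\rho^b,k^{\pm,b})\to(\rho,k^\pm)$ in $L^1$.

Write the integrand of $\A$ as
\[
 \Big[\frac{|j|^2}{4\chi(\rho)}+\Hc(k^+|1-\rho)+\Hc(k^-|\rho)\Big]
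 +\Big[B(\rho)+D(\rho)-1-k^+\log\tilde B(\rho)-k^-\log\tilde D(\rho)\Big].
\]
The first bracket is nonnegative and jointly convex, and equals $1$ when the fluxes
vanish. By Jensen's inequality its integral increases by at most $(2+T)b$. The
integral of the second bracket converges, since $\log\tilde B$ and $\log\tilde D$
are bounded and continuous. Hence
$\limsup_{b\to0}\A(\rho^b,j^b,k^{\pm,b})\le I_T(\rho)$.

Fix $b$. Set $E=j^b/(2\chi(\rho^b))$, $a^+=k^{+,b}/B(\rho^b)$ and
$a^-=k^{-,b}/D(\rho^b)$, all equal to zero for $t\le b$. These functions are smooth.
Let $\eta^N\to u$. Let $\QQ_N$ be the law of the chain from $\eta^N$ in which
creation and annihilation rates are multiplied by $a^+$ and $a^-$, and the exchange
rate across $\{x,x+e_q\}$ by $\exp\{(\eta(x)-\eta(x+e_q))E_q/N\}$.

The relative entropy of $\QQ_N$ with respect to $\PP_{\eta^N}$ is $O(n)$. So
tightness and the replacement of Lemma~\ref{l:repl} hold in $\QQ_N$-probability. By
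Dynkin's formula, every limit point of $X$ is a bounded weak solution of
\[
 \partial_tw=\Delta w-\nabla\cdot(2\chi(w)E)+a^+B(w)-a^-D(w),\qquad w_0=u .
\]
Such a solution is unique, by Duhamel's formula, the bound
$\|\nabla S_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$ and Gronwall's lemma. Thus
$X\to\rho^b$ under $\QQ_N$. By Lemma~\ref{l:repl} again, the relative entropy
divided by $n$ converges to
\[
 \iint\chi(\rho^b)|E|^2+B(\rho^b)\Hc(a^+|1)+D(\rho^b)\Hc(a^-|1)
 =\A(\rho^b,j^b,k^{\pm,b}).
\]
For small $b$, the entropy inequality now gives the claimed bound along every
sequence $\eta^N\to u$, and along every subsequence. The uniform statement follows
by contradiction.
\end{proof}

\section{Properties of the quasi-potential}\label{s:V}

Let $\E\subset\M$ be the set of stationary solutions of \eqref{e:pde}. By the
maximum principle and elliptic regularity, its elements are uniformly bounded away
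from $0$ and $1$, and $\E$ is compact in every $C^k$. Equation \eqref{e:pde} is a
gradient flow whose orbits are precompact in $C^2$ for $t\ge1$. So the distance
from any solution to $\E$ tends to zero. Linear interpolation shows that $V$ is
finite on $\E\times\E$.

\begin{lemma}\label{l:connect}
Let $u$ have mass in $(0,1)$. If $u_k\to u$ in $\M$ and $w_k\to u$ in $L^2$, then
$V(u_k,w_k)\to0$.
\end{lemma}

\begin{proof}
Fix $s,h>0$ and concatenate three paths. The heat flow from $u_k$ to $S_su_k$, with
zero fluxes, costs at most $c_+s$.

Next move linearly from $S_su_k$ to $S_sw_k$ in time $h$, with $j=\nabla\rho$ and
$k^\pm=(\partial_t\rho)^\pm$. Both endpoints converge in $C^2$ to $S_su$, which is
bounded away from $0$ and $1$. So this costs at most $C_sh$ for large $k$.

Finally follow the heat flow backwards from $S_sw_k$ to $w_k$, with $j=2\nabla\rho$
and $k^\pm=0$. This costs at most $c_+s+\mathcal S(w_k)-\mathcal S(S_sw_k)$, where
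$\mathcal S(w)=\int w\log w+(1-w)\log(1-w)$ is continuous for $L^2$ convergence.
Let $k\to\infty$, then $h\to0$, then $s\to0$.
\end{proof}

\begin{lemma}\label{l:stable}
There are $0<\delta_0<\delta_1$ such that the balls $U_i^{\delta_1}$ are disjoint,
and solutions of \eqref{e:pde} started in the closure of $U_i^{\delta_0}$ stay in
$U_i^{\delta_1/2}$ and converge to $r_i$, uniformly in the initial value.
\end{lemma}

\begin{proof}
Fix $\delta_1$ with disjoint balls. Take $\sigma<\delta_1/2$ so small that $r_i$ is
the only zero of $F$ in $[r_i-\sigma,r_i+\sigma]\subset(0,1)$. We have
$\|\rho_t-S_t\rho_0\|_\infty\le c_+t$. Put $t_0=\sigma/(4c_+)$ and choose
$\delta_0<\sigma/2$ such that $\|S_{t_0}u-r_i\|_\infty\le\sigma/2$ on the closure of
$U_i^{\delta_0}$. Then $\|\rho_t-r_i\|_{-2}<\sigma$ for $t\le t_0$. After $t_0$,
compare $\rho$ with the spatially constant solutions started from $r_i\pm\sigma$.
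\end{proof}

\begin{lemma}\label{l:classes}
The set $\E$ is a finite disjoint union of compact sets $K_1,\dots,K_\ell$ such that
$V=0$ on each $K_a\times K_a$, and $K_i=\{r_i\}$ for $i\le m$.
\end{lemma}

\begin{proof}
The map $v\mapsto\Delta v+F(v)$ from $C^{2,1/2}$ to $C^{0,1/2}$ is polynomial and has
a Fredholm derivative. By Lyapunov--Schmidt reduction, $\E$ is locally the image,
under an analytic embedding, of a real analytic subset of a finite-dimensional
ball. Each point of a real analytic set can be joined to all nearby points of the
set by rectifiable arcs inside it \cite[Section 6]{BM}. So the classes of points of
$\E$ that can be joined in $\E$ by arcs that are Lipschitz in the supremum norm are
open in $\E$. By compactness they are compact and finite in number. Each well is
isolated in $\E$ by Lemma~\ref{l:stable}.

Let $(v(s))_{s\in[0,1]}$ be such an arc. The path $\rho_t=v(t/T)$ has fluxes $j=0$,
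$k^-=D(\rho)$ and $k^+=B(\rho)+v'(t/T)/T$ for large $T$. Its cost is $O(1/T)$.
\end{proof}

We may now write $V_{ab}$ for the value of $V$ on $K_a\times K_b$, and $U_a^\delta$
for the open $\delta$-neighbourhood of $K_a$. The next lemma shows that only wells
can trap the chain. It uses the classical instability of nonconstant equilibria
\cite{Ma}.

\begin{lemma}\label{l:descent}
For every $u\in\M$ there is a well $r_i$ with $V(u,r_i)=0$.
\end{lemma}

\begin{proof}
The set $\mathcal Z=\{v\in\E:V(u,v)=0\}$ is a union of classes, hence compact. By
Lemma~\ref{l:connect} it contains the limit points of the solution started from $u$.
Let $v\in\mathcal Z$ have maximal mass.

Suppose that $v$ is not constant. Some partial derivative of $v$ is then a
sign-changing element of the kernel of $\Delta+F'(v)$. So the principal eigenvalue
of this operator is positive; let $\psi>0$ be its eigenfunction. There is $s_0>0$
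such that $v+s\psi\in\M$ is a strict subsolution for $0<s\le s_0$. The solution
started from $v+s\psi$ increases to some $v_s\in\E$. A strict subsolution cannot
touch $v_s$ from below, so increasing the parameter from $s$ to $s_0$ shows that
$v_s\ge v+s_0\psi$. By Lemma~\ref{l:connect}, $V(v,v_s)\to0$ as $s\to0$. As $V$ takes
finitely many values on $\E\times\E$, we get $v_s\in\mathcal Z$ for small $s$. This
contradicts maximality.

So $v$ is a zero $r$ of $F$. If it is not a well, then $F>0$ just to its right or
$F<0$ just to its left. In the first case, the constant solutions started slightly
above $r$ converge to the next zero $r'$, so $V(r,r')=0$. Either $r'$ is a well or
the first case occurs again. Since $F(1)<0$, we reach a well. The second case is
symmetric.
\end{proof}

\begin{lemma}\label{l:lsc}
For every $\eps>0$ there is $\delta>0$ such that $I_T(\rho)\ge V_{ab}-\eps$ whenever
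$T\ge1$, $\rho_0\in\overline{U_a^\delta}$ and $\rho_T\in\overline{U_b^\delta}$.
\end{lemma}

\begin{proof}
Otherwise there are paths $\rho^k$ on $[0,T_k]$ of cost at most $V_{ab}-\eps$, with
$\rho^k_0\to v\in K_a$ and $\rho^k_{T_k}\to v'\in K_b$. By Lemma~\ref{l:I}, along a
subsequence they converge on $[0,1]$ to a path $\rho$, and $\rho^k_t\to\rho_t$ in
$L^2$ for almost every $t$. Fix such a $t$, small enough that $\rho_t$ has mass in
$(0,1)$. Then
\[
 V_{ab}\le I_t(\rho)+V(\rho_t,\rho_t^k)+\big[I_{T_k}(\rho^k)-I_t(\rho^k)\big]
 +V(\rho^k_{T_k},v').
\]
By Lemma~\ref{l:connect} and lower semicontinuity of $I_t$, the upper limit of the
right-hand side is at most $V_{ab}-\eps$, a contradiction.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Motion among the wells}
For $\kappa>0$ write $t_\kappa=\lceil e^{\kappa n}\rceil$. All bounds below hold for
large $N$.

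\begin{lemma}\label{l:stay}
For $\delta\in(0,\delta_0]$ there are $T_\delta,\kappa_\delta>0$ such that, from any
$\eta\in U_i^{\delta_0}$, with probability at least $1-e^{-\kappa_\delta n}$,
\[
 X_t\in U_i^{\delta_1}\ \text{ for }0\le t\le e^{\kappa_\delta n},\qquad
 X_t\in U_i^\delta\ \text{ for }T_\delta\le t\le e^{\kappa_\delta n}.
\]
Moreover $V_{ij}>0$ for distinct $i,j\le m$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:stable}, there is $T_\delta$ such that solutions started in the
closure of $U_i^{\delta_0}$ lie in $U_i^{\delta/2}$ after time $T_\delta$. By the
remark after Lemma~\ref{l:I}, the two conclusions hold up to time $2T_\delta$ outside
an event of probability $e^{-3\kappa_\delta n}$, for some $\kappa_\delta>0$. Iterate at
the multiples of $T_\delta$. Comparing with Proposition~\ref{p:ld}b) gives
$V_{ij}\ge\kappa_{\delta_0}$.
\end{proof}

\begin{lemma}\label{l:memory}
Let $\delta\in(0,\delta_0]$ and $0<\kappa<\min(\kappa_\delta,\kappa_{\delta_0})$. Then
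\begin{enumerate}[a)]
\item $\max_\eta\PP_\eta\big(X_s\notin U^\delta\text{ for all integers }
1\le s\le t_\kappa/2\big)\le\exp(-e^{\kappa n/3})$;
\item $\min_\eta\PP_\eta(X_{t_\kappa}\in U^\delta)\to1$;
\item $\max_{\eta,\xi\in U_i^{\delta_0}}
\|p_{t_\kappa}(\eta,\cdot)-p_{t_\kappa}(\xi,\cdot)\|_{\TV}\to0$ for each $i\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The mass $\mathsf m$ of a solution of \eqref{e:pde} satisfies
$c_-(1-\mathsf m)-c_+\mathsf m\le\dot{\mathsf m}\le c_+(1-\mathsf m)-c_-\mathsf m$. So,
with probability at least $1/2$, $X_1$ lies in a fixed compact set of profiles with
mass in $(0,1)$. By Lemma~\ref{l:descent}, from each profile in this set there is a
path of cost at most $\kappa/4$ that reaches a well and then rests there. By
Proposition~\ref{p:ld}b) and a finite covering, there is an integer $T$ with
$\min_\eta\PP_\eta(X_T\in U^\delta)\ge e^{-\kappa n/2}$. Iterate using the Markov
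property.

b) Combine a) with Lemma~\ref{l:stay}.

c) Take $h,\delta'$ from Proposition~\ref{p:coal} with $\eps=\kappa/2$, where we may
assume $\delta'\le\delta_0$. Let $T=\max(T_{\delta'/2},T_{\delta_0})$. Couple two
copies by successive attempts of duration $T+2h$. In each attempt they run
independently for time $T$, and then their laws after a further time $2h$ are coupled
maximally. Once equal, they move together.

If both copies are in $U_i^{\delta_0}$ when an attempt begins, then with probability
at least $1/2$ both are in $U_i^{\delta'/2}$ a time $T$ later. The attempt therefore
succeeds with probability at least $\frac12e^{-\kappa n/2}$. By Lemma~\ref{l:stay},
outside an event of probability $2e^{-\kappa_{\delta_0}n}$, both copies are in
$U_i^{\delta_0}$ at the beginning of every attempt before time $t_\kappa$. The number
of these attempts is of order $e^{\kappa n}$, so one of them succeeds with
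probability tending to $1$.
\end{proof}

\begin{lemma}\label{l:trans}
Let $\eps>0$. If $\delta$ is small enough, and $\kappa$ is small enough given
$\delta$, then for distinct $i,j\le m$ and $\eta\in U_i^\delta$,
\[
 e^{-n(V_{ij}+\eps)}\le\PP_\eta(X_{t_\kappa}\in U_j^\delta)
 \le\PP_\eta\big(X_s\in U_j^\delta\text{ for some integer }s\le n^2t_\kappa\big)
 \le e^{-n(V_{ij}-\eps)}.
\]
\end{lemma}

\begin{proof}
For the lower bound, use Lemma~\ref{l:stay} to get close to $r_i$. Then use
Proposition~\ref{p:ld}b) along a nearly optimal path to $r_j$, and
Lemma~\ref{l:stay} again to remain in $U_j^\delta$.

For the upper bound, take $\delta$ so small that the sets $U_a^\delta$, $a\le\ell$,
are disjoint and Lemma~\ref{l:lsc} holds with $\eps/(4\ell)$. Let $\mathsf U$ be their
union. By compactness there is $T_0$ such that every solution of \eqref{e:pde} is in
$\mathsf U$ at one of the times $1,\dots,T_0$. By the remark after Lemma~\ref{l:I} and
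the Markov property, there is $T$ such that avoiding $\mathsf U$ at the times
$1,\dots,T$ has probability at most $e^{-n\max V_{ab}}$, from any configuration.

Put $t=n^2t_\kappa$. Outside an event of probability $te^{-n\max V_{ab}}$, successive
integer-time visits to $\mathsf U$ up to time $t$ are at most $T$ apart. If
$U_j^\delta$ is visited, erase the loops from the sequence of indices visited. We
obtain distinct $i=a_0,a_1,\dots,a_p=j$ and integers
$s_1<s_1'\le s_2<\dots<s_p'\le t$ with
\[
 s_q'-s_q\le T,\qquad X_{s_q}\in U_{a_{q-1}}^\delta,\qquad X_{s_q'}\in U_{a_q}^\delta .
\]
By Proposition~\ref{p:ld}a) and Lemma~\ref{l:lsc}, the $q$-th passage has conditional
probability at most $\exp\{-n(V_{a_{q-1}a_q}-\eps/(2\ell))\}$. A union bound and the
triangle inequality bound the total by $C(tT)^\ell e^{-n(V_{ij}-\eps/2)}$. Take
$\kappa<\eps/(4\ell)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:meta}}
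a) Fix $i$ and drop it from $\tau_i,J_i$. Take $\kappa$ as in Lemma~\ref{l:memory}. By
Lemma~\ref{l:stay}, $\tau>e^{\kappa_{\delta_0}n}\gg t_\kappa$ with probability
$1-o(1)$, uniformly over $U_i^\delta$. With Lemma~\ref{l:memory}c), this shows that the
laws of $(\tau,J)$ for any two starting points in $U_i^\delta$ are $o(1)$ apart in total
variation. Fix one starting point $\eta^*$ and set
\[
 G_j(t)=\PP_{\eta^*}(\tau>t,J=j),\qquad G=\sum_{j\ne i}G_j,\qquad\pi_N(i,j)=G_j(0).
\]
The function $G$ is continuous, and we define $\beta=\beta_N(i)$ by $G(\beta)=e^{-1}$.
Then $t_\kappa/\beta\to0$.

Let $\sigma$ be the first time after $s$ at which $X\in U^\delta$. By
Lemma~\ref{l:memory}a), $\sigma\le s+t_\kappa$ with probability $1-o(1)$. If
$\tau>\sigma$, then $X_\sigma\in U_i^\delta$. The strong Markov property at $\sigma$
gives, uniformly in $s,t\ge0$,
\begin{equation}\label{e:mult}
 G_j(s+t+t_\kappa)\le G(s)G_j(t)+o(1),\qquad
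 G_j(s+t)\ge G(s+t_\kappa)G_j(t)-o(1).
\end{equation}
Let $g$ be a subsequential limit of the monotone functions $G(\beta\,\cdot)$. Summing
\eqref{e:mult} over $j$ gives $g(s+t)=g(s)g(t)$ for almost all $s,t>0$. Also
$g(1-)\ge e^{-1}\ge g(1+)$. Hence $g(t)=e^{-t}$, and the convergence is uniform. Taking
$t=0$ in \eqref{e:mult} now gives the first claim.

By Lemma~\ref{l:memory}a) again,
$\max_{\eta\in\Omega_N}\PP_\eta(\tau>2\beta)\le e^{-2}+o(1)$. So $\tau/\beta$ has
uniformly exponential tails, and its mean tends to $1$.

b) Given $\eps>0$, take $\delta'\le\delta$ and $\kappa\le\eps$ for which
Lemmas~\ref{l:memory} and~\ref{l:trans} hold with radius $\delta'$. From any
configuration, the chain hits $\bigcup_{j\ne i}U_j^{\delta'}$ within time $2t_\kappa$
with probability at least $\frac12e^{-n(H_i+\eps)}$. So
$\EE_\eta\tau\le4t_\kappa e^{n(H_i+\eps)}$, which gives the upper bound.

For the lower bound, start in $U_i^{\delta'}$ and let $\tau'$ be the first integer time
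in $\bigcup_{j\ne i}U_j^{\delta'}$. By Lemma~\ref{l:stay},
$\tau'\le\tau+T_{\delta'}+1$ with probability $1-o(1)$. Consider the last integer time
before $\tau'$ at which $X\in U_i^{\delta'}$. From then on, the chain either reaches
another $U_j^{\delta'}$ within $t_\kappa$ steps, or avoids $U^{\delta'}$ for $t_\kappa$
steps. Summing over the possible values of this time gives
\[
 \PP_\eta(\tau'\le t)\le(t+1)\big(me^{-n(H_i-\eps)}+\exp(-e^{\kappa n/3})\big).
\]
For $\eps<H_i/2$ and $t=e^{n(H_i-2\eps)}$ this tends to zero. By a), $\beta\ge t/2$ for
large $N$. Finally, $H_i>0$ by Lemma~\ref{l:stay}.

c) At each jump of $Y$, the configuration lies in the set $U_j^\delta$ just entered. By
the strong Markov property and the uniformity in a), the successive holding times and
destinations of $Y_{\cdot\beta_N}$ converge jointly to those of the chain with rates
$q$. A state of total rate zero has a holding time that tends to infinity. Since the
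rates are bounded, convergence in the Skorohod topology follows. The last claim is
Lemma~\ref{l:memory}b), applied from time $t\beta_N-t_\kappa$. \qed

\subsection{Proof of Theorem~\ref{t:mix}}
We compare the chain with an explicit $m$-state chain, through the meeting time of two
independent copies. Constants $C$, and those implicit in $\asymp$, depend only on $m$ and
$\alpha$. Recall that if the worst-case distance to equilibrium is at most $\alpha$ at time
$t$, then it is at most $(2\alpha)^k$ at time $kt$.

\emph{Step 1: mixing and meeting.} Fix $\eps>0$, and take $\delta$ and $\kappa\le\eps$ as in
Lemmas~\ref{l:memory} and~\ref{l:trans}. Run two independent copies. Let $\tau^*$ be the first
positive multiple of $t_\kappa$ at which they lie in the same $U_i^\delta$, $i\le m$. Let $M_N$
be the maximum of $\EE\tau^*$ over the initial pair.

After $\tau^*$, Lemma~\ref{l:memory}c) couples the copies within time $t_\kappa$ with
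probability $1-o(1)$. Conversely, Lemma~\ref{l:memory}b) gives $\mu_N(U^\delta)\to1$, so some
$U_i^\delta$ has measure at least $1/(2m)$. At any time after $C\tmix(\alpha)$, both copies are
in this set with probability at least $(4m)^{-2}$. Hence
\begin{equation}\label{e:meet}
 \tmix(\alpha)\le CM_N,\qquad M_N\le C\big(\tmix(\alpha)+t_\kappa\big).
\end{equation}
If $m=1$, then $M_N\le2t_\kappa$. Also $\tmix(\alpha)$ is bounded below, since the masses
started from the empty and the full configuration stay apart for a positive time. This proves
the theorem for $m=1$.

Let $m\ge2$ from now on. Removing an arc from a tree leaves a forest with two roots, so
$\Gamma\ge\min_iH_i>0$.

\emph{Step 2: comparison.} Let $\bar Y$ be the Markov chain on $\{1,\dots,m\}$ with rates
$e^{-nV_{ij}}$. Let $\bar M_N$ be the maximal expected meeting time of two independent copies of
$\bar Y$, observed at positive integer times. We use \cite[Chapter 6, Lemma 3.4]{FW}, which
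states the following. Suppose the state space of a discrete-time chain is divided into $L$
cells, and the probability of going in one step from any point of cell $a$ to cell $b\ne a$ is
within a factor $K$ of $P_{ab}>0$. Then the expected number of steps needed to reach a given
union of cells is within a factor $K^{4^L}$ of a quantity that depends only on $(P_{ab})$, on
that union and on the initial cell.

Observe the two copies of the particle system at those multiples of $t_\kappa$ at which both are
in $U^\delta$. This gives a Markov chain with cells $U_i^\delta\times U_j^\delta$. By
Lemma~\ref{l:memory}b), one step takes an expected time between $t_\kappa$ and $2t_\kappa$. It
takes more than $n^2t_\kappa$ with probability at most $2^{-n^2}$. By independence and
Lemmas~\ref{l:stay} and~\ref{l:trans}, the hypothesis holds with
\[
 P_{(i,j),(k,l)}=e^{-n(V_{ik}+V_{jl})},\qquad K=4e^{2\eps n},
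\]
where $V_{ii}=0$. By the triangle inequality for $V$, it holds for the two copies of $\bar Y$
with the same $P$ and with $K=C$. Therefore
\begin{equation}\label{e:compare}
 |\log M_N-\log\bar M_N|\le C\eps n+C .
\end{equation}

\emph{Step 3: the finite chain.} The argument of Step 1 shows that $\bar M_N\asymp1+\bar t$,
where $\bar t$ is the $\alpha$-mixing time of $\bar Y$. Let $Q$ be the generator of $\bar Y$, let
$\lambda_1,\dots,\lambda_{m-1}$ be the nonzero eigenvalues of $-Q$, and put
$t_*=1/\min_k\operatorname{Re}\lambda_k$.

Testing with an eigenfunction gives $\bar t\ge t_*\log(1/(2\alpha))$. On row vectors of sum zero,
$e^{tQ}$ is an $\ell^1$ contraction with spectral radius $e^{-t/t_*}$. By the Cayley--Hamilton
theorem, its $(m-1)$-th power has norm at most $2^me^{-t/t_*}$. So $\bar t\asymp t_*$.

By the theorem of Dmitriev and Dynkin \cite{DD}, the eigenvalues of any $m$-state generator
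satisfy $|\arg\lambda_k|\le\pi/2-\pi/m$. Hence $t_*\asymp\sum_k1/\lambda_k$. As in \cite{We}, we
use the matrix-forest theorem $\det(z-Q)=\sum_{k\ge1}\Sigma_kz^k$, where $\Sigma_k$ is the sum,
over spanning forests with $k$ roots, of the product of the rates of their arcs. It gives
\[
 \sum_k\frac1{\lambda_k}=\frac{\Sigma_2}{\Sigma_1}\asymp e^{n(W_1-W_2)}=e^{n\Gamma}.
\]
Thus $\bar M_N\asymp e^{n\Gamma}$. Combine this with \eqref{e:meet} and \eqref{e:compare}, and let
$\eps\to0$. \qed

\section{Optimality of the range of $\alpha$}\label{s:opt}

The threshold $1/2$ in Theorem~\ref{t:mix} cannot be raised, even for Example~\ref{ex:dfl}.

\begin{proposition}
Suppose that $m=2$ and $c(1-\eta)=c(\eta)$. Then $\Gamma>0$, but $\tmix(\alpha)\le e^{o(n)}$ for
every $\alpha>1/2$.
\end{proposition}

\begin{proof}
Let $\kappa$ be small and put $\nu_i=p_{t_\kappa}(\eta^i,\cdot)$ for some
$\eta^i\in U_i^{\delta_0}$. By Lemma~\ref{l:memory}b) and c), from any initial law the law at time
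$2t_\kappa$ is within $o(1)$ of $a\nu_1+(1-a)\nu_2$, where $a$ is the probability of being in
$U_1^{\delta_0}$ at time $t_\kappa$. For the initial law $\mu_N$ we have $a\to1/2$ by symmetry.
Hence $\max_\eta\|p_{2t_\kappa}(\eta,\cdot)-\mu_N\|_{\TV}\le1/2+o(1)$, and $\kappa$ is arbitrarily
small.
\end{proof}

\section{List of symbols}\label{s:sym}

\begin{center}
\begin{tabular}{lll}
$n=N^d$, $c_\pm$ & number of sites, bounds on the flip rates & Eqn.~\eqref{e:gen}, Ass.~\ref{a:c}\\
$B,D,F$ & macroscopic reaction terms & Eqn.~\eqref{e:pde}\\
$\M$, $X_t$, $S_t$ & profiles, density of the chain, heat semigroup & Sec.~\ref{s:res}\\
$p_t$, $p_t^0$ & kernels of the chain and of stirring & Sec.~\ref{s:res}\\
$r_i$, $U_i^\delta$, $U^\delta$ & wells and their neighbourhoods & Sec.~\ref{s:res}\\
$\A$, $I_T$, $V$ & action, rate functional, quasi-potential & Eqn.~\eqref{e:I}\\
$H_i$, $\Gamma$ & tunnelling and mixing exponents & Eqn.~\eqref{e:Gamma}\\
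$Z$ & number of discrepancies & Sec.~\ref{s:coupling}\\
$\E$, $K_a$ & stationary solutions and their classes & Lemma~\ref{l:classes}\\
$t_\kappa$ & the time $\lceil e^{\kappa n}\rceil$ & Sec.~\ref{s:proofs}
\end{tabular}
\end{center}

\end{document}
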